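# Intersection motives of Baily–Borel compactifications

Claude

*Autonomous unpublished manuscript*

**Weight truncation and the action of the Hecke algebra**

## 0. Introduction

Let $j:Y\to Y^*$ be the compactification of a modular curve, and $\mathcal F$ the coefficient system attached to a representation of $\mathrm{GL}_2$. The cohomology of $j_*\mathcal F$ is the realization of a Chow motive on which the Hecke correspondences act (Scholl [S]). Its Frobenius traces therefore make sense without the choice of a cohomology theory, and its Chow groups are Hecke modules.

In higher dimension the Baily–Borel compactification is singular, and $j_*\mathcal F$ is replaced by the intersection complex. Morel [M1] proved that a pure perverse sheaf $\mathcal K$ of weight $a$ over a finite field satisfies
$$j_{!*}\mathcal K=w_{\le a}Rj_*\mathcal K .$$
For $\mathrm{GU}(p,q)$ she deduced a formula for the restriction of the intersection complex, and of a whole family of weighted complexes, to each boundary stratum. This gives their Frobenius traces. These results have been extended to other groups and to Hecke correspondences ([M2], [Z]), and to more general integral models ([LS], [Wu]). All these statements concern $\ell$-adic sheaves.

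To lift them to motives one wants the vanishing of morphisms from motives of low weight to motives of higher weight. This is an open conjecture, already for abelian varieties. The following is known without it.

- Ayoub and Zucker [AZ] constructed the truncation in weight zero.
- Wildeshaus [W1] constructed a Chow motive realizing the intersection complex of a Baily–Borel compactification. It is defined up to a non-unique isomorphism. Each Hecke correspondence is extended by a separate choice, so the relations of the Hecke algebra are only guaranteed modulo homological equivalence.
- This ambiguity disappears for certain coefficients, for which the boundary avoids the critical weights (see [W3]).
- Vaish [V] obtained a canonical motive, given by a weight truncation, for certain Shimura varieties. They include the threefolds, most fourfolds and the Siegel sixfold.

We construct the motivic truncations in every dimension, equivariantly for the Hecke action. Let $(G,\mathcal X)$ be a Shimura datum whose connected centre is isogenous to the product of a split torus and a torus of compact type. This covers all adjoint data, including the exceptional ones, and all data of Hodge type. Let $\mathcal V$ be a coefficient motive (Definition 5.1.1). Examples are the unit motive for any $G$, and the motive $\mu V$ of any irreducible representation $V$ of $\mathrm{GU}(p,q)$.

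**Theorem A** (5.1.4, 5.1.5, 5.3.1).

1. *Each of Morel's weighted complexes is the realization of a $G(\mathbb A_f)$-equivariant motive $W^{\ge t}(\mathcal V)=w_{\le\underline a}\,j_*\mathcal V$. Here $w_{\le \underline a}$ is the truncation functor of a t-structure.*
2. *The middle truncation $IM(\mathcal V)$ realizes the intersection complex, and at each level it is a Chow motive up to shift. Up to a unique isomorphism, it is the only equivariant extension of $\mathcal V$ that has this realization and is of abelian type along the strata.*
3. *The Hecke algebra acts, as an algebra and modulo rational equivalence, on the resulting Chow motive of intersection cohomology.*

*For $\mathrm{GU}(p,q)$ the same holds on the integral models at every hyperspecial place, for the Hecke operators away from its residue characteristic.*

**Theorem B** (5.2.1). *For $\mathrm{GU}(p,q)$ with $p>q$, Morel's formula [M1, Théorème 5.2.2] for the restriction of $W^{\ge t}$ to a stratum holds in the Grothendieck group of motives over that stratum.*

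The proof combines two known ideas. The first is Looijenga's local Hecke operator. It fixes a boundary stratum pointwise, and its eigenvalues on local cohomology detect the weights ([Lo], [LR]). The second is the use of Kimura's nilpotence theorem on the boundary, due to Wildeshaus ([W1], [W2]).

Our observation is that on equivariant motives the local Hecke operator becomes an automorphism of the identity functor. Nilpotence lifts its eigenspaces from cohomology to motives. Equivariant morphisms commute with it, so they vanish between different eigenspaces. This replaces the conjecture. Multiplication by an integer plays a similar role for abelian schemes in [DM].

Two things are not proved. First, our uniqueness statement is equivariant. We do not show that at a single level the motive has no non-zero endomorphism vanishing on the open stratum; in this respect [V] gives more in the cases it covers. Second, Theorem A includes $p=q$ but Theorem B does not (Remark 5.2.2). Note also that Morel's $\ell$-adic theorems are inputs to our proofs.

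Part 1 recalls the geometry of the compactifications. Part 2 draws from Pink's theorem what we need about local Hecke operators. Part 3 treats motives of abelian type and equivariant motives. The truncation is constructed in Part 4 and applied in Part 5.

## 1. Shimura varieties and their integral models

### 1.1 Notation

Let $(G,\mathcal X)$ be a pure Shimura datum in the sense of [P1, 2.1], with the above condition on the centre, and let $F$ be its reflex field. We treat two settings together.

**(I)** $B=\operatorname{Spec}F$ and $\mathbb A=\mathbb A_f$. We use the canonical models.

**(II)** $G=\mathrm{GU}(p,q)$ is the group of [M1, 1.2] for an imaginary quadratic field $E$. The place $v$ of $F$ has residue characteristic $p_0$ unramified in $E$. We put $B=\operatorname{Spec}\mathcal O_{F,(v)}$ and $\mathbb A=\mathbb A_f^{p_0}$. The level at $p_0$ is $G(\mathbb Z_{p_0})$, and we use the integral models of [La1].

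Put $\mathcal G=G(\mathbb A)$. A *level* is a neat compact open subgroup $K\subset\mathcal G$. Let $j:M^K\to M^{K*}$ be the Baily–Borel compactification over $B$, and $d$ its relative dimension. For $K'\subset gKg^{-1}$ there is a finite morphism $T_g:M^{K'*}\to M^{K*}$. The limits $M\subset M^*$ over all levels carry a continuous right action of $\mathcal G$.

Fix a prime $\ell$ and an integer $b\ge2$, both invertible on $B$.

### 1.2 Stratification of the boundary

Let $P_0=G,P_1,\dots,P_\nu$ represent the conjugacy classes of admissible parabolic subgroups; in (II), take the standard ones. Let $i_r:M_r^K\to M^{K*}$ be the union of the strata of type $P_r$. It is smooth over $B$, of pure relative dimension $d_r$. We order the indices so that $d_r$ is non-increasing. Then each $M^K_0\cup\dots\cup M^K_r$ is open. Put $M_r=\varprojlim M_r^K$.

A rational boundary component with parabolic subgroup $P$ determines a normal subgroup $Q\subset P$ containing the unipotent radical $N$. It also determines a pure Shimura datum with group $Q/N$, which again satisfies our condition on the centre ([P1, 4.11], [P2, 3.7]). The weight cocharacter of this datum is rational, is central in $P/N$, and depends only on $P$.

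For $P=P_r$ we write $Q_r$, $N_r$, $G_r=Q_r/N_r$ and $\omega_r$ for these objects. Put
$$\mathcal P_r=P_r(\mathbb A),\qquad \mathcal N_r=N_r(\mathbb A),\qquad \mathcal L_r=\mathcal P_r/\mathcal N_r,\qquad z_r=\omega_r(b)\in\mathcal L_r .$$
For $\mathrm{GU}(p,q)$ and $n=p+q$, we have $\omega_r(\lambda)=\operatorname{diag}(\lambda^2I_r,\lambda I_{n-2r},I_r)$.

**Lemma 1.2.1.** *There is a closed $\mathcal P_r$-stable subscheme $Y_r\subset M_r$ with $M_r=Y_r\times^{\mathcal P_r}\mathcal G$. The group $\mathcal N_r$ acts trivially on $Y_r$, and so does the central element $z_r$ of $\mathcal L_r$.*

*Proof.* Consider setting (I). Let $X_r$ be the union of the boundary components with parabolic subgroup $P_r$, so that
$$M_r^K(\mathbb C)=P_r(\mathbb Q)\backslash X_r\times\mathcal G/K .$$
The projection to $\mathcal P_r\backslash\mathcal G/K$ is constant on each of Pink's strata, and these are defined over $F$ [P1, 12.3]. In the limit we obtain an equivariant morphism from $M_r$ to the profinite set $\mathcal P_r\backslash\mathcal G$. Let $Y_r$ be its fibre over the base point. Its complex points are the classes $[x,h]$ with $h\in\mathcal P_r$.

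The group $N_r(\mathbb Q)$ acts trivially on $X_r$ and is dense in $\mathcal N_r$. So $\mathcal N_r$ fixes these points. The element $z_r$ is rational, central modulo $\mathcal N_r$, and acts trivially on $X_r$. So it fixes them too. This suffices, since the strata are reduced.

In (II) the same argument applies to the generic fibre, because $G(\mathbb Q_{p_0})=P_r(\mathbb Q_{p_0})G(\mathbb Z_{p_0})$ and $\omega_r(b)\in G(\mathbb Z_{p_0})$. The conclusions extend over $B$ because the strata are smooth. ∎

We call a point $[x,h]$ *special* if $x$ is special for its boundary datum.

### 1.3 Kuga families

In (I), a *Kuga family* $f:A\to M^K$ is the abelian scheme given by a mixed Shimura datum with group $H\rtimes G$. Here $H$ is a rational representation of Hodge type $\{(-1,0),(0,-1)\}$, possibly zero. In (II), it is a power of the universal abelian scheme.

**Fact 1.3.1** ([P1, 6.25, 7.17, 9.21, 12.4], see also [W1, §8]; in (II), [La1, 6.4.1.1, 7.2.4.1] and [La2, 2.15, §3]). *There is a smooth projective $B$-scheme $\bar A$ and a morphism $\pi:\bar A\to M^{K*}$ with the following properties.*

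1. *$\pi^{-1}(M^K)=A$, and its complement is a relative strict normal crossings divisor.*
2. *Each stratum $Z$ of the normal crossings stratification maps into a single $M_r^K$.*
3. *A finite étale cover of $Z$ is a torsor under a split torus, over a torsor under an abelian scheme, over a finite étale $M^K_r$-scheme. The abelian scheme is attached to the part of Hodge weight $-1$ of $\operatorname{Lie}(H\rtimes N_r)$.*

## 2. Coefficient systems and local Hecke operators, after Pink

In this part all schemes are replaced by their generic fibres.

### 2.1 Equivariant systems

An *equivariant system* on $M_r$ or $M^*$ is a family $(\mathcal K_K)$ of constructible $\overline{\mathbb Q}_\ell$-complexes, with transitive morphisms $T_g^*\mathcal K_K\to\mathcal K_{K'}$. We require $\mathcal K_K=(T_{1*}\mathcal K_{K'})^{K/K'}$ when $K'$ is normal in $K$. The functors $i_r^*$, $Ri_{r*}$ and $\mathcal H^n$ preserve such systems.

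An algebraic representation $V$ of $G$ gives a system $\mathcal FV$ on $M$. As in [M1], $V$ has *weight* $m$ if $\omega_0(\lambda)$ acts by $\lambda^m$.

For $y\in Y_r(\mathbb C)$, put $\mathcal H^n_y=\varinjlim_K\mathcal H^n(\mathcal K_K)_y$. The stabilizer of $y$ lies in $\mathcal P_r$ and acts smoothly on this space. We use the action induced by the right action on étalé spaces. The stalk at level $K$ is the subspace fixed by the stabilizer of $y$ in $K$. If $\mathcal N_r$ acts trivially on $\mathcal H^n_y$, then the central element $z_r$ preserves each of these subspaces.

**Definition 2.1.1.** A system on $M_r$ is *balanced* if, for all $n$ and all special $y\in Y_r(\mathbb C)$:

- (a) $\mathcal N_r$ acts trivially on $\mathcal H^n_y$;
- (b) on each $\mathcal H^n(\mathcal K_K)_y$ the eigenvalues of $z_r$ lie in $b^{\mathbb Z}$, and the generalized eigenspace of $b^k$ is pure of weight $k$ as a representation of a small open subgroup of $\operatorname{Gal}(\bar F/F)$.

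These conditions on stalks pass to subquotients and extensions. For (a), this is because $\mathcal N_r$ is a union of compact subgroups.

### 2.2 Pink's theorem

Work in setting (I). Take a rational boundary component, with groups $N\subset Q\subset P$ and pure datum $(G',\mathcal X')$. There is a $Q(\mathbb A_f)$-equivariant morphism $\iota:M(G',\mathcal X')\to M^*$. It extends to a morphism $\bar\iota$ of Baily–Borel compactifications, finite at each level [P1, 7.6].

**Theorem 2.2.1** ([P2, 5.3.1], and [P2, 4.8] for Hecke operators). *There are arithmetic subgroups $\Gamma_K$ of the centralizer of $G'$ in $P/N$, and canonical isomorphisms*
$$\iota^*R^nj_*(\mathcal FV)_K\simeq\mathcal F\Big(\bigoplus_{s+s'=n}H^s\big(\Gamma_K,H^{s'}(\operatorname{Lie}N,V)\big)\Big).$$
*Let $h\in Q(\mathbb A_f)$ and $K'\subset hKh^{-1}$. The transition morphism on the left corresponds to the transition morphism of $\mathcal F$ for the image of $h$ in $G'(\mathbb A_f)$, composed with restriction from $\Gamma_K$ to $\Gamma_{K'}$.*

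**Proposition 2.2.2.** *In both settings, for $c\ge0$ and $0<r_1<\dots<r_c$, the system*
$$i_{r_c}^*Ri_{r_{c-1}*}i_{r_{c-1}}^*\cdots Ri_{r_1*}i_{r_1}^*Rj_*\mathcal FV$$
*is balanced. (For $c=0$ this means $\mathcal FV$.)*

*Proof.* The stalks in (II) embed into those in (I). The embedding respects the actions, since $\omega_r(b)\in G(\mathbb Z_{p_0})$. So we work in (I), by induction on $c$, for all Shimura data at once. After translating by $\mathcal P_{r_c}$, we may assume $y=[x,1]$.

Let $c=0$ and let $V$ have weight $m$. On the étalé space we have $[u,x,1]z_0=[z_0^{-1}u,x,1]$, so $z_0$ acts by $b^{-m}$. By the reciprocity law at $x$, the Galois action is a sum of characters attached to algebraic Hecke characters of weight $-m$. This proves the case $c=0$.

Let $c\ge1$. Write our system as $\Psi(i_{r_1}^*Rj_*\mathcal FV)$, where $\Psi$ is the composite of the remaining functors. It suffices to treat $\Psi(\mathcal H)$ for $\mathcal H=i_{r_1}^*R^nj_*\mathcal FV$. Let $\mathcal E$ be a cohomology stalk of $\Psi(\mathcal H)$ at $y$, at infinite level.

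Let $\beta$ run over the pairs consisting of a rational boundary component of type $P_{r_1}$ and a point $x'$ of its partial compactification lying over $x$. For each $\beta$, the map $\bar\iota$ sends $[x',1]$ to $y$. Form $\Psi$ on $M(G',\mathcal X')^*$, using the inverse images of the strata, and apply it to $\iota^*\mathcal H$. Let $\mathcal E_\beta$ be the corresponding stalk at $[x',1]$. Pull-back gives a map
$$\mathcal E\longrightarrow\prod_\beta\mathcal E_\beta .$$

This map is injective. Indeed, at level $K$, finitely many boundary Shimura varieties form a finite étale cover of $M_{r_1}^K$. The sheaf $\mathcal H_K$ is a direct factor of the direct image of its pull-back to this cover. Direct image by the finite maps between the compactifications commutes with $\Psi$. So the stalk at $y$ injects into the sum of the stalks at its preimages. After conjugation by $G(\mathbb Q)$ and translation, each preimage is represented by some $\beta$.

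For each $\beta$, the group $Q_{r_c}$ is contained in $Q$. The projection $Q\to G'$ carries $N_{r_c}$ and $\omega_{r_c}$ to the unipotent radical and the weight cocharacter attached to $x'$ [P1, Chapter 4]. Hence our map commutes with $\mathcal N_{r_c}$ and with a lift of $z_{r_c}$.

By Theorem 2.2.1, $\mathcal E_\beta$ is a union of finite sums of stalks attached to representations of $G'$ and to sequences of length $c-1$. These satisfy (a) and (b) by induction. So $\mathcal E$ satisfies (a). Each finite-level subspace of $\mathcal E$ is then stable under $z_{r_c}$ and embeds in a finite product of the $\mathcal E_\beta$. This gives (b). ∎

## 3. Motives of abelian type and equivariant motives

Fix a field $\Lambda\subset\overline{\mathbb Q}\subset\overline{\mathbb Q}_\ell$. Let $D(X)$ be the stable $\infty$-category of Beilinson motives over $X$ with coefficients in $\Lambda$, and $D_c(X)$ its constructible part. We use the six operations, localization, purity and continuity [CD1]. The $\ell$-adic realization commutes with the six operations on $D_c$ [CD2, 7.2]. We write $\mathcal H^n(C)$ for the cohomology sheaves of the realization of $C$.

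We also use the Chow weight structure on $D_c$ [H], through these properties:

- $f^*$ preserves Chow weights $\le0$, and $f^!$ preserves Chow weights $\ge0$;
- $\pi_*\mathbb 1(e)[2e]$ has Chow weight $0$ if $\pi$ is proper with regular source;
- $\operatorname{Hom}(C,C'[1])=0$ if $C$ has Chow weights $\le0$ and $C'$ has Chow weights $\ge0$.

### 3.1 Motives of abelian type

Let $Z$ be smooth over $B$, or over $\mathcal O_F[1/\Sigma]$ for a finite set of primes $\Sigma$ containing $\ell$. Consider the objects $f_*\mathbb 1(e)[2e]$, where $f:A\to Z$ is smooth and proper and its geometric fibres are disjoint unions of abelian varieties. Let $\mathcal C(Z)$ consist of the direct factors of their finite sums. Let $\mathcal A(Z)\subset D_c(Z)$ be the thick subcategory they generate.

The next lemma is a variant of Wildeshaus's conservativity theorems [W2], proved by his method.

**Lemma 3.1.1.** *Let $C\in\mathcal A(Z)$. The sheaves $\mathcal H^n(C)$ are lisse and have a weight filtration. Moreover:*

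1. *An endomorphism of $C$ that is zero on all $\mathcal H^n(C)$ is nilpotent. In particular, realization on the generic fibre is conservative on $\mathcal A(Z)$.*
2. *If each $\mathcal H^n(C)$ has weights $\le n$ (resp. $\ge n$), then $C$ has Chow weights $\le0$ (resp. $\ge0$).*
3. *If $Z$ is connected with generic point $\eta$, then $K_0(\mathcal A(Z))$ injects into the Grothendieck group of the semisimple category of homological motives of abelian type over $\eta$.*

*Proof.* We may assume $Z$ connected. Let $\mathcal J$ be the ideal of morphisms of $\mathcal C(Z)$ that vanish on all $\mathcal H^n$.

An endomorphism $u$ in $\mathcal J$ is nilpotent at each point of $Z$, by Kimura's theorem [Ki, 7.5]. By continuity, some $u^e$ vanishes on a dense open subset. By noetherian induction, some $u^{e'}$ vanishes on the complement. The localization triangle gives $u^{e+e'}=0$. Thus idempotents and isomorphisms lift modulo $\mathcal J$.

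Morphisms in $\mathcal C(Z)$ are given by Chow groups, which surject onto those of the fibres at $\eta$. So $\mathcal C(Z)/\mathcal J$ is a full subcategory, stable under direct factors, of the category of homological motives of abelian type over $\eta$. Since $\eta$ has characteristic zero, the latter is semisimple abelian ([Li], [J]).

By [Bo, 4.3.2, 5.2.2], $\mathcal C(Z)$ is the heart of a bounded weight structure on $\mathcal A(Z)$. By [Bo, 5.3.1] the two categories have the same Grothendieck group. This gives (3).

Let $(C^i)$ be a weight complex of $C$. By semisimplicity modulo $\mathcal J$, we may remove contractible direct factors until all differentials lie in $\mathcal J$. Consider the spectral sequence
$$E_1^{i,k}=\mathcal H^k(C^i)\ \Longrightarrow\ \mathcal H^{i+k}(C).$$
Here $d_1=0$, and $E_1^{i,k}$ is lisse and pure of weight $k$. So the sequence degenerates, and
$$\operatorname{Gr}^W_k\mathcal H^{i+k}(C)=\mathcal H^k(C^i).$$
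Under the hypothesis of (2) we get $C^i=0$ for $i<0$ (resp. $i>0$). Under that of (1), the endomorphism acts on every $C^i$ through $\mathcal J$, hence nilpotently. On bounded objects, the weight complex functor detects Chow weights and has nilpotent kernel [Bo, 3.3.1]. This proves (2) and (1). ∎

### 3.2 Motives coming from toroidal compactifications

For a motive $C$ on $M^{K*}$, put $C^{(0)}=C$, and let $C^{(r+1)}$ be the fibre of $C^{(r)}\to i_{r*}i_r^*C^{(r)}$. Localization gives
$$i_r^*C^{(r)}=i_r^!C,\qquad C^{(\nu+1)}=0. \tag{1}$$
In particular, $C$ is an iterated extension of the $i_{r*}i_r^!C$.

Fix $\pi:\bar A\to M^{K*}$ as in Fact 1.3.1. Let $\mathcal T\subset D_c(M^{K*})$ be the thick subcategory generated by the $\pi_*\mathbb 1_{\bar Z}(e)$, where $\bar Z$ is the closure of a stratum of $\bar A$.

**Lemma 3.2.1.** *The category $\mathcal T$ contains $j_*f_*\mathbb 1$ and is stable under the $i_{r*}i_r^*$. The functors $i_r^*$ and $i_r^!$ send it into $\mathcal A(M_r^K)$. On $\mathcal T$, all these functors commute with restriction to the fibres over $B$. The same holds over $\mathcal O_F[1/\Sigma]$ once the data of Fact 1.3.1 are spread out.*

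*Proof.* Let $\mathcal T'\subset D_c(\bar A)$ be the thick subcategory generated by the $\mathbb 1_{\bar Z}(e)$. Each $\bar Z$ is smooth, so $\mathcal T'$ is stable under duality by purity. For the same reason, duality on $\mathcal T'$ commutes with restriction to the fibres.

The category $\mathcal T'$ is also generated by the extensions by zero of the $\mathbb 1_Z(e)$. So it is stable under $u_!u^*$ for every inclusion $u$ of a locally closed union of strata. It is then stable under $u_*u^*$: this is clear for $u$ closed, follows by duality for $u$ open, and follows in general by composition. These functors commute with restriction to the fibres.

Proper base change transfers these statements to $\mathcal T$. It also shows that $i_r^*\mathcal T$ lies in the thick subcategory generated by the $g_!\mathbb 1(e)$, where $g:Z\to M^K_r$ is a stratum. A torsor under a split torus is a fibre product of line bundles with their zero sections removed. So Fact 1.3.1(3) and localization give $g_!\mathbb 1\in\mathcal A(M_r^K)$. The assertions on $i_r^!$ follow from (1). ∎

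### 3.3 Equivariant motives

Following [RS, 2.2], extend $D$ to all affine schemes by continuity, and to prestacks by taking limits. We regard locally profinite groups as schemes. For a continuous action of such a group $\mathcal G$ on a scheme $X$, put
$$D^{\mathcal G}(X)=D(X/\mathcal G)=\varprojlim_{[n]}D(X\times\mathcal G^n).$$
By smooth base change and continuity, $i_r^*$, $i_{r*}$ and $i_r^!$ commute with the pull-backs in this diagram. They are therefore defined termwise on equivariant motives, and localization and (1) remain valid.

Suppose that a profinite group $K$ acts trivially on $X$. By continuity, $D^K(X)$ is the category of comodules in $D(X)$ over the coalgebra of locally constant functions $K\to\Lambda$. This coalgebra is cosemisimple. So each object is the direct sum of its isotypic parts, and $D(X)\to D^K(X)$ is the inclusion of the direct factor of trivial type.

Now let $X$ be $M^*$ or $M_r$ with the group $\mathcal G$, or $Y_r$ with the group $\mathcal P_r$. Let $p_K:X\to X^K$ be the projection to a finite level. For an equivariant motive $C$, put
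$$C_K=(p_{K*}C)^K\in D(X^K).$$
The action gives transitive morphisms $T_g^*C_K\to C_{K'}$, and $C_K=(T_{1*}C_{K'})^{K/K'}$ for $K'$ normal in $K$. If all $C_K$ are constructible, their realizations form an equivariant system.

**Lemma 3.3.1.** *The functors $C\mapsto C_K$ commute with colimits and with $i_r^*$, $i_{r*}$, $i_r^!$. They are jointly conservative as $K$ runs over any cofinal set of levels.*

*Proof.* The morphism $p_K$ is a limit of finite morphisms. By continuity and proper base change, $p_{K*}$ commutes with colimits and with base change. So does the projection to an isotypic part. Both also commute with direct images. With (1), this proves the first assertion.

The isotypic decomposition gives $p_{K*}C=\varinjlim_{K'}T_{1*}C_{K'}$. If the $C_{K'}$ vanish, then all $p_{K*}C$ vanish. The images of the $p_K^*$ generate $D(X)$, so $C=0$. ∎

**Lemma 3.3.2.** *Let $u$ be an endomorphism of an equivariant motive $C$. Suppose that each $u_K$ is killed by a non-zero polynomial with roots in a countable set $\Omega'\sqcup\Omega''\subset\Lambda$. Then $C=C'\oplus C''$, where $C'_K$ (resp. $C''_K$) is the sum of the generalized eigen-summands of $C_K$ for the eigenvalues in $\Omega'$ (resp. $\Omega''$).*

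*Proof.* Let $C''$ be the colimit of a sequence $C\to C\to\cdots$ in which each map $u-\lambda$, $\lambda\in\Omega'$, occurs infinitely often. Define $C'$ in the same way from $\Omega''$. By Lemma 3.3.1, $C'_K$ and $C''_K$ are as stated, and $C\to C'\oplus C''$ is an isomorphism. ∎

## 4. Weight truncation of equivariant motives

### 4.1 Truncation on a stratum

**Definition 4.1.1.** An object $C\in D^{\mathcal G}(M_r)$ is *of abelian type* if $C_K\in\mathcal A(M_r^K)$ for all $K$. We write $\mathcal D(M_r)$ for the thick subcategory of objects of abelian type whose realization is balanced.

For $a\in\mathbb Z\cup\{\pm\infty\}$, let ${}^w\mathcal D^{\le a}(M_r)$ (resp. ${}^w\mathcal D^{>a}(M_r)$) consist of the $C\in\mathcal D(M_r)$ such that all $\mathcal H^n(C_K)$ have weights $\le a-d_r$ (resp. $>a-d_r$). The shift by $d_r$ matches the perverse normalization of [M1].

**Proposition 4.1.2.**

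1. *Every $C\in\mathcal D(M_r)$ is a direct sum $w_{\le a}C\oplus w_{>a}C$, with $w_{\le a}C\in{}^w\mathcal D^{\le a}(M_r)$ and $w_{>a}C\in{}^w\mathcal D^{>a}(M_r)$.*
2. *If $C'\in{}^w\mathcal D^{\le a}(M_r)$ and $C''\in{}^w\mathcal D^{>a}(M_r)$, then $R\operatorname{Hom}(C',C'')=0$ in $D^{\mathcal G}(M_r)$.*

*Proof.* We drop the index $r$ from $Y_r,\mathcal P_r,\mathcal N_r,\mathcal L_r,z_r$. The map $\mathcal G\to\mathcal P\backslash\mathcal G$ has a continuous section, so Lemma 1.2.1 gives $D^{\mathcal G}(M_r)=D^{\mathcal P}(Y)$. Under this equivalence, $(C|_Y)_{K\cap\mathcal P}$ is the restriction of $C_K$ to the image $Y^K$ of $Y$, which is open and closed in $M^K_r$.

*Step 1: the functor $D^{\mathcal L}(Y)\to D^{\mathcal P}(Y)$ is fully faithful. Its image consists of the objects that are of trivial type for every compact open subgroup of $\mathcal N$.*

The Čech nerve of $Y/\mathcal N\to Y/\mathcal P$ gives
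$$D^{\mathcal P}(Y)=\varprojlim_{[n]}D^{\mathcal N}(Y\times\mathcal L^n),$$
where $\mathcal N$ acts trivially on $Y\times\mathcal L^n$. The group $\mathcal N$ is the increasing union of compact open subgroups $\mathcal N'$, so $D^{\mathcal N}=\varprojlim D^{\mathcal N'}$. Each functor $D(Y\times\mathcal L^n)\to D^{\mathcal N'}(Y\times\mathcal L^n)$ is the inclusion of the objects of trivial type. Passing to the limit proves the claim.

*Step 2: every $C\in\mathcal D(M_r)$ lies in this image.*

After enlarging $\mathcal N'$, we may assume $\mathcal N'=K_0\cap\mathcal N$ for a compact open subgroup $K_0\subset\mathcal G$. Let $K$ be a level that is normal in $K_0$. Then $\mathcal N'$ acts on $C_K|_{Y^K}$ through a finite quotient.

The complement of the invariants is an object of $\mathcal A(Y^K)$. Its cohomology sheaves are lisse, and by 2.1.1(a) they vanish at the special points. Every connected component contains such a point, so this complement is zero by Lemma 3.1.1(1). Lemma 3.3.1, applied with the group $K_0\cap\mathcal P$, shows that $C|_Y$ is of trivial type for $\mathcal N'$.

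*Step 3: the decomposition.*

The element $z$ is central in $\mathcal L$ and acts trivially on $Y$. It thus defines an automorphism of the identity of the prestack $Y/\mathcal L$. This gives an automorphism $\theta$ of the identity functor of $D^{\mathcal L}(Y)$, which induces the action of $z$ on stalks. By Steps 1 and 2, $\theta$ is an automorphism of the identity functor of $\mathcal D(M_r)$.

By 2.1.1(b) and lissity, the eigenvalues of $\theta$ on $\mathcal H^n(C_K)$ lie in $b^{\mathbb Z}$, and the generalized eigensheaf of $b^k$ is pure of weight $k$. By Lemma 3.1.1(1), the endomorphism $\theta_K$ of the motive $C_K$ is killed by a non-zero polynomial with roots in $b^{\mathbb Z}$. Apply Lemma 3.3.2 with
$$\Omega'=\{b^k:k\le a-d_r\},\qquad\Omega''=\{b^k:k>a-d_r\}.$$
This proves (1).

*Step 4: the vanishing.*

For $\lambda\in\Omega'$, the endomorphism $\theta-\lambda$ of $C''$ is invertible, since it is so at each level. By naturality of $\theta$, precomposition with $\theta-\lambda$ is invertible on $R\operatorname{Hom}(C',C'')$. This complex is therefore unchanged when $C'$ is replaced by its colimit along these maps, as in Lemma 3.3.2. That colimit is zero, which proves (2). ∎

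The two summands are defined by $\theta$, so they do not depend on $\ell$.

### 4.2 Glued t-structures

Let $\mathcal D\subset D^{\mathcal G}(M^*)$ consist of the objects $C$ such that
$$i_{r_c}^*i_{r_{c-1}*}i_{r_{c-1}}^*\cdots i_{r_1*}i_{r_1}^*C\in\mathcal D(M_{r_c})\qquad\text{for all }0\le r_1<\dots<r_c .$$
This is a thick subcategory. It is stable under the $i_{r*}i_r^*$, because $i_s^*i_{r*}$ is zero for $s<r$ and is the identity for $s=r$. It is then stable under their direct factors $i_{r*}w_{>a}i_r^*$. By (1), $i_r^!$ sends $\mathcal D$ into $\mathcal D(M_r)$.

For $\underline a=(a_0,\dots,a_\nu)$, define
$$\begin{aligned}{}^w\mathcal D^{\le\underline a}&=\{C\in\mathcal D:\ i_r^*C\in{}^w\mathcal D^{\le a_r}(M_r)\text{ for all }r\},\\ {}^w\mathcal D^{>\underline a}&=\{C\in\mathcal D:\ i_r^!C\in{}^w\mathcal D^{>a_r}(M_r)\text{ for all }r\}.\end{aligned}$$

**Theorem 4.2.1.** *The pair $({}^w\mathcal D^{\le\underline a},{}^w\mathcal D^{>\underline a})$ is a t-structure on $\mathcal D$, and both halves are stable under shifts. Moreover, $R\operatorname{Hom}(C,C')=0$ for every $C'\in{}^w\mathcal D^{>\underline a}$ and every $C\in D^{\mathcal G}(M^*)$ such that $i_r^*C\in{}^w\mathcal D^{\le a_r}(M_r)$ for all $r$.*

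*Proof.* We glue as in [M1, 4.3]. By (1), $R\operatorname{Hom}(C,C')$ is an iterated extension of the $R\operatorname{Hom}(i_r^*C,i_r^!C')$. These vanish by Proposition 4.1.2(2).

For $C\in\mathcal D$, put $C_{-1}=C$ and define successively
$$C_r=\operatorname{fib}\big(C_{r-1}\to i_{r*}w_{>a_r}i_r^*C_{r-1}\big)\in\mathcal D. \tag{2}$$
Then $i_r^*C_r=w_{\le a_r}i_r^*C_{r-1}$, and the restrictions to the $M_s$ with $s<r$ are unchanged. Hence $C_\nu\in{}^w\mathcal D^{\le\underline a}$. The cone of $C_\nu\to C$ is an iterated extension of the $i_{r*}w_{>a_r}i_r^*C_{r-1}$. These lie in ${}^w\mathcal D^{>\underline a}$, because $i_s^!i_{r*}=0$ for $s\ne r$. ∎

We write $w_{\le\underline a}C=C_\nu$, and $w_{>\underline a}C$ for the cone.

## 5. Weighted motives on Baily–Borel compactifications

### 5.1 Weighted motives

**Definition 5.1.1.** Let $V$ be a representation of $G$ of weight $m$. A *coefficient motive* for $V$ is an object $\mathcal V\in D^{\mathcal G}(M)$ such that:

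- for each $K$, $\mathcal V_K[m]$ is a direct factor of $f_*\mathbb 1(e)[2e]$ for some Kuga family $f:A\to M^K$ and some $e$;
- the realization of $\mathcal V$ is the equivariant system $\mathcal FV$.

**Examples 5.1.2.** The unit object is a coefficient motive for the trivial representation of any $G$.

Let $G=\mathrm{GU}(p,q)$ and $\Lambda\supset E$. Let $\tilde f:\tilde A\to M$ be the limit of the universal abelian schemes over all levels and all isogenies (of degree prime to $p_0$ in (II)). The group $\mathcal G$ acts on $\tilde A$, so $\tilde f_*\mathbb 1$ is equivariant. Isogenies induce isomorphisms of motives. Hence $\tilde f_*\mathbb 1$ is $K$-equivariantly the pull-back of the motive of the universal abelian scheme over $M^K$.

Choose $\alpha\in\mathcal O_E$ such that $\alpha$ and $\bar\alpha$ are multiplicatively independent. The endomorphism $\alpha$ of $\tilde A$ commutes with $\mathcal G$. By Lemmas 3.1.1(1) and 3.3.2, its eigenvalues $\alpha$ and $\bar\alpha$ cut out equivariant direct factors $h_+$ and $h_-$ of $\tilde f_*\mathbb 1[1]$. They realize the two constituents of the dual of the standard representation $E^n$. The similitude character $c$ is realized by $\mathbb 1(1)$, with the action of $\mathcal G$ twisted by the appropriate power of the character $|c|_{\mathbb A}$.

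Since $G_\Lambda\simeq\mathrm{GL}_n\times\mathbb G_m$, every irreducible $V$ is the tensor product of a Schur functor of the first constituent, a non-negative power of the determinant of the second, and a power of $c$. Take the power of the determinant minimal. The same operations on $h_+$, $h_-$ and $\mathbb 1(1)$ define a coefficient motive $\mu V$. At finite level this is a case of Ancona's construction [A].

Let $\mathcal V$ be a coefficient motive. Lemmas 3.2.1 and 3.3.1 and Proposition 2.2.2 show that $j_*\mathcal V\in\mathcal D$.

**Definition 5.1.3.** For $t=(t_1,\dots,t_\nu)$, put $a_0=d-m$ and $a_r=d_r-m-t_r$. Define
$$W^{\ge t}(\mathcal V)=w_{\le\underline a}\,j_*\mathcal V,\qquad IM(\mathcal V)=w_{\le(d-m,\dots,d-m)}\,j_*\mathcal V .$$

We normalize the intersection complex by $IC(\mathcal FV)=j_{!*}(\mathcal FV[d])[-d]$.

**Theorem 5.1.4.** *Fix a level $K$.*

1. *The generic fibre of $W^{\ge t}(\mathcal V)_K$ extends over some $\mathcal O_F[1/\Sigma]$, so that its realization on each closed fibre is Morel's complex $w_{\le\underline a}Rj_*\mathcal FV$. In (II), this also holds on the fibre at $v$.*
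2. *The realization of $IM(\mathcal V)_K$ is $IC(\mathcal FV)$, on these fibres and on the generic fibre.*

*Proof.* Write $W\to j_*\mathcal V_K\to W'$ for the truncation triangle at level $K$. By (2), it lies in the category $\mathcal T$ of §3.2. By continuity, its generic fibre extends to a triangle in the corresponding category over some $\mathcal O_F[1/\Sigma]$. In (II) it is also given over $B$.

Over either base, Lemma 3.2.1 shows that $i_r^*W$ and $i_r^!W'$ are of abelian type. It also shows that their formation, and that of $j_*\mathcal V_K$, commutes with restriction to a closed fibre. Their cohomology sheaves are lisse, of weights $\le a_r-d_r$ and $>a_r-d_r$ respectively. On a closed fibre their perverse cohomology sheaves therefore have weights $\le a_r$ and $>a_r$. These conditions characterize Morel's truncation triangle [M1, 4.3], which proves (1).

The perverse sheaf $\mathcal FV[d]$ is pure of weight $d-m$. So (2) holds on closed fibres by Morel's formula $j_{!*}=w_{\le d-m}Rj_*$ [M1, Théorème 4.1.4]. It amounts to the conditions, for $r>0$,
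$$\mathcal H^n(i_r^*W)=0\quad(n\ge d-d_r),\qquad\mathcal H^n(i_r^!W)=0\quad(n\le d-d_r).$$
These sheaves are lisse on the models of the strata over $\mathcal O_F[1/\Sigma]$. Hence they also vanish on the generic fibre. ∎

**Theorem 5.1.5.**

1. *If $\mathcal V$ and $\mathcal V'$ are coefficient motives of the same weight, then restriction gives an isomorphism of equivariant Hom complexes*
$$R\operatorname{Hom}(IM(\mathcal V),IM(\mathcal V'))\xrightarrow{\ \sim\ }R\operatorname{Hom}(\mathcal V,\mathcal V').$$
2. *Let $C\in D^{\mathcal G}(M^*)$ extend $\mathcal V$. Suppose that all $i_r^*C$ are of abelian type, and that each $C_K$ realizes $IC(\mathcal FV)$ on the generic fibre. Then there is a unique isomorphism $C\simeq IM(\mathcal V)$ extending the identity of $\mathcal V$.*
3. *If $\mathcal V_K[m]$ is a direct factor of $f_*\mathbb 1(e)[2e]$, then $IM(\mathcal V)_K[m]$ is a direct factor of $\pi_*\mathbb 1(e)[2e]$, for $\pi$ as in Fact 1.3.1.*

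*Proof.* (1) By Theorem 4.2.1, the left side equals $R\operatorname{Hom}(IM(\mathcal V),j_*\mathcal V')$. By adjunction this is the right side.

(2) Direct image by the finite maps $T_g$ preserves intermediate extensions. A morphism between intermediate extensions is determined by its restriction to the open stratum. So $C$ and $IM(\mathcal V)$ realize the same equivariant system, and $i_r^*C\in{}^w\mathcal D^{\le d-m}(M_r)$ for all $r$.

By Theorem 4.2.1, the map $C\to j_*\mathcal V$ lifts uniquely to $IM(\mathcal V)$. The lift is an isomorphism on realizations. By Lemma 3.1.1(1) it is an isomorphism on every stratum at every level. It is thus an isomorphism.

(3) Put $I=IM(\mathcal V)_K[m]$ and $\Pi=\pi_*\mathbb 1(e)[2e]$. On closed fibres the realization of $I$ is pure of weight $0$ [BBD, 5.3.2]. So $\mathcal H^n(i_r^*I)$ has weights $\le n$, and $\mathcal H^n(i_r^!I)$ has weights $\ge n$. By Lemma 3.1.1(2), $i_r^*I$ has Chow weights $\le0$ and $i_r^!I$ has Chow weights $\ge0$. The same holds for $\Pi$. Hence
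$$\operatorname{Hom}(i_r^*I,i_r^!\Pi[1])=\operatorname{Hom}(i_r^*\Pi,i_r^!I[1])=0 .$$
By (1) of §3.2, the maps $j^*I\to j^*\Pi\to j^*I$ that define the direct factor extend to maps $I\to\Pi\to I$. The composite is the identity on the open stratum, hence on the realization of $I$. By Lemma 3.1.1(1), applied on each stratum, it is an isomorphism. ∎

### 5.2 Restrictions of the weighted motives to the strata

Let $G=\mathrm{GU}(p,q)$ with $p>q$, and $\Lambda=\overline{\mathbb Q}$. Then $\nu=q$. We have $G_r=\mathrm{GU}(p-r,q-r)$ for $r<q$, and $G_q=\mathrm{GU}(1,0)$. We take $K$ sufficiently small in the sense of [M1, 3.5], and recall the notation of [M1, 5.2].

Let $S\subset\{1,\dots,r\}$ contain $r$. Put $P_S=\bigcap_{e\in S}P_e$, with unipotent radical $N_S$. Its Levi quotient is the product of a linear factor and a unitary factor containing $G_r$. For $g\in G(\mathbb A_f)$, let
$$H_{g,S}=gKg^{-1}\cap P_S(\mathbb Q)Q_r(\mathbb A_f).$$
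The image of $H_{g,S}$ in the Levi quotient is an extension of a compact open subgroup $K_{g,S}\subset G_r(\mathbb A_f)$ by an arithmetic subgroup $\Gamma_{g,S}$ of the linear factor.

The stratum $i:Z\to M^{K*}$ indexed by $(r,g)$ is the Shimura variety of $G_r$ at level $K_{g,\{r\}}$. Let $I_S$ be a set of representatives of
$$P_S(\mathbb Q)Q_r(\mathbb A_f)\backslash P_r(\mathbb Q)Q_r(\mathbb A_f)/H_{g,\{r\}} .$$
Each $h\in I_S$ gives a finite étale map $T_h$ from the Shimura variety of level $K_{hg,S}$ to $Z$. In (II), we include $G(\mathbb Z_{p_0})$ in $K$ and choose $g$ and $h$ integral at $p_0$.

Let $U'$ be a representation of the linear factor and $U$ an irreducible representation of $G_r$. Then $K_{g,S}$ acts on $H^s(\Gamma_{g,S},U')$ through a finite quotient, which defines an Artin motive. We write $\mu H^s(\Gamma_{g,S},U'\otimes U)$ for its tensor product with $\mu U$, and extend this notation additively.

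Finally, let $V$ be irreducible of weight $m$. Let $V_S^{s'}$ be the part of $H^{s'}(\operatorname{Lie}N_S,V)$ on which $\omega_r$ has weights $\ge t_r+m$ and $\omega_e$ has weights $<t_e+m$ for each $e\in S-\{r\}$.

**Theorem 5.2.1.** *For $t\in\mathbb Z^q$, the following equality holds in $K_0(\mathcal A(Z))$:*
$$\big[i^*W^{\ge t}(\mu V)_K\big]=\sum_{r\in S\subset\{1,\dots,r\}}\ \sum_{h\in I_S}\ \sum_{s,s'}(-1)^{|S|-1+s+s'}\big[T_{h*}\,\mu H^s(\Gamma_{hg,S},V_S^{s'})\big].$$

*Proof.* By Lemma 3.1.1(3), it suffices to compare the two sides as virtual homological motives over a generic point $\eta$ of $Z$. Let $\mathcal R$ be the category of finite sums of motives $\mu U\otimes\rho$ over $\eta$. Here $U$ is an irreducible representation of $G_r$ and $\rho$ is an irreducible Artin motive.

*Realization is injective on $K_0(\mathcal R)$.* Every open subgroup of the absolute Galois group of $\eta$ has Zariski dense image in $G_r$. For $r=q$ this is the reciprocity law. For $r<q$, the image contains an arithmetic subgroup of $\mathrm{SU}(p-r,q-r)$, which is Zariski dense in that group. On the two-dimensional abelianization of $G_r$, the reciprocity morphism is, up to inversion,
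$$\lambda\longmapsto(\lambda^{p-r}\bar\lambda^{q-r},\lambda\bar\lambda).$$
This is an isogeny because $p\ne q$.

It follows that the realizations of the $\mu U\otimes\rho$ are irreducible and pairwise non-isomorphic. This proves the injectivity. It also shows that $\mathcal R$ is stable under direct factors.

*Both sides lie in $K_0(\mathcal R)$.* For the right side this is the projection formula. By the proof of Lemma 3.2.1, the left side is a combination of direct factors of Tate twists of motives of the abelian torsors in Fact 1.3.1(3).

As a representation of $G_r$, the part of Hodge weight $-1$ of $\operatorname{Lie}(H\rtimes N_r)$ is a multiple of the standard representation. So over a finite extension of $\eta$, these torsors are unions of abelian varieties isogenous to powers of the universal abelian variety for $G_r$. The motives of such powers are sums of motives $\mu U$, by the polarization $h_-\simeq h_+^\vee(-1)$ and Schur–Weyl duality. The torsors therefore have their motives in $\mathcal R$.

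*The realizations agree.* We may take $\ell$ split in $E$, so that all representations are defined over $\mathbb Q_\ell$. On the fibres at almost all places, the realization of our equality is [M1, Théorème 5.2.2], by Theorem 5.1.4. So the two virtual lisse sheaves have the same Frobenius traces on a model of $Z$. By Chebotarev's theorem, they have the same class at $\eta$. ∎

In (II) the equality restricts to the special fibre. It thus holds for motives in characteristic $p_0$ at every hyperspecial place.

**Remark 5.2.2.** If $p=q$, the reciprocity morphism above is not surjective. The boundary abelian varieties then carry Weil classes, and realization no longer separates the $\mu U\otimes\rho$. This is the step that requires $p>q$.

### 5.3 Hecke operators and the trace formula

We return to a general datum and a coefficient motive $\mathcal V$. Let $ih_K(\mathcal V)$ be the direct image of $IM(\mathcal V)_K[m]$ on $B$. By Theorem 5.1.5(3) it is a Chow motive, namely a direct factor of a Tate twist of the motive of $\bar A$. Let $\mathcal H(\mathcal G,K)$ be the Hecke algebra with coefficients in $\Lambda$.

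**Theorem 5.3.1.** *There is a canonical homomorphism of algebras*
$$\mathcal H(\mathcal G,K)\longrightarrow\operatorname{End}\big(ih_K(\mathcal V)\big)$$
*whose realization is the usual action on intersection cohomology.*

*Proof.* Equivariance gives transitive maps $ih_K\to ih_{K'}$ for $K'\subset gKg^{-1}$, with $ih_K=(ih_{K'})^{K/K'}$ when $K'$ is normal in $K$. For any motive $C$ over $B$, the space $\varinjlim_{K'}\operatorname{Hom}(C,ih_{K'})$ is therefore a smooth representation of $\mathcal G$. Its $K$-invariants are $\operatorname{Hom}(C,ih_K)$.

So $\operatorname{Hom}(C,ih_K)$ is an $\mathcal H(\mathcal G,K)$-module, functorially in $C$. Yoneda's lemma gives the homomorphism. On realizations, the transition maps of $IM(\mathcal V)$ are the unique extensions of those of $\mathcal FV$. Hence they induce the usual action. ∎

In particular, the Hecke algebra acts on all the motivic cohomology groups of $ih_K(\mathcal V)$.

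**Corollary 5.3.2.** *In setting (II), let $\Phi$ be the Frobenius endomorphism of the special fibre of $ih_K(\mathcal V)$. For $\varphi\in\mathcal H(\mathcal G,K)$ and $k\ge0$, the motivic trace of $\Phi^k\varphi$ lies in $\Lambda$ and satisfies*
$$(-1)^m\operatorname{Tr}(\Phi^k\varphi)=\sum_n(-1)^n\operatorname{Tr}\big(\Phi^k\varphi,\ H^n(M^{K*}_{\bar v},IC(\mathcal FV))\big).$$
*It is also the alternating trace on the crystalline realization of $ih_K(\mathcal V)$.*

*Proof.* Every Weil cohomology computes the trace of an endomorphism of a Chow motive. Apply Theorem 5.1.4(2) and proper base change. ∎

For $\varphi=1$, the right side is the quantity computed by the trace formula of [M1, 5.3].
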